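# The Turing-invariant functions, almost everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the analogue of Martin's conjecture for Lebesgue measure. Every measurable Turing-invariant function is, almost everywhere, either constant in degree or the join of its argument with a fixed *continuous* degree. That degree is unique, and every continuous degree occurs. We also show that Turing equivalence is not measure universal: even a treeable measure-preserving relation can fail to reduce to it. Every Borel injection of the Turing degrees into themselves is the identity on a cone, and every Borel order embedding is the identity everywhere. Under determinacy, part 1 of Martin's conjecture holds for every function except possibly those that are unchanged by joining a random real.

## 1. Introduction

Coskey, Hamkins and Miller [CHM] asked how far equivalence relations on the c.e. sets mirror the Borel hierarchy. They singled out orbit relations and the degree relations $\equiv_1$, $\equiv_m$, $\equiv_T$. On the c.e. sets the degree relations are now understood. Under computable reducibility, $\equiv_1$ and $\equiv_m$ are $\Sigma^0_3$-complete [FFN], and $\equiv_T$ is $\Sigma^0_4$-complete [IMNN]. In particular, every orbit relation of [CHM] reduces to Turing equivalence.

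On the Borel side, the underlying problem is to determine the definable maps into the Turing degrees. A function $f:2^\omega\to2^\omega$ is *Turing invariant* if $x\equiv_T y$ implies $f(x)\equiv_T f(y)$. Martin's conjecture classifies such functions under the axiom of determinacy, AD (see [MSS]). Part 1 says that on a cone, $f$ is either constant in degree or satisfies $f(x)\ge_T x$. Part 2 says that functions of the second kind are prewellordered, with the jump as successor.

### Previous results

- The conjecture holds for uniformly invariant functions and for regressive functions (Steel [St], Slaman–Steel [SS]).
- Part 2 holds for Borel order-preserving functions [SS]. Part 1 holds for order-preserving functions, and for functions that lie above each constant on a cone (Lutz–Siskind [LS]).
- In December 2026, Steifer [Ste] proved that if $f$ is Borel, Turing invariant and countable-to-one, then for each $b$ we have $b\le_T f(b\oplus r)$ with positive probability. Hence $\equiv_T$ is not a universal countable Borel equivalence relation, which answered a question of Kechris. Together with [LS], this gives part 1 for countable-to-one Borel functions.
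- In September 2026, OpenAI [OAI] proved that the Turing degrees have no nontrivial automorphism.

### New results

Turing-invariant sets obey a zero-one law for Lebesgue measure $\lambda$, as they do for cones. So Martin's problem has a natural measure version. Since $x'\equiv_T x\oplus 0'$ almost everywhere, one might guess that the only nonconstant solutions are the functions $x\mapsto x\oplus c$. This is false, but it becomes true when $c$ ranges over J. Miller's continuous degrees [Mi], the degrees of points of $[0,1]^\omega$.

For $w\in[0,1]^\omega$ and all but countably many $x$, there is a least Turing degree that computes both $x$ and $w$. It has a Borel representative $J_w(x)$, defined in Section 2.

**Theorem A.** *Let $f:2^\omega\to2^\omega$ be Lebesgue measurable and Turing invariant. Then exactly one of the following holds.*

1. *There is $c\in2^\omega$ with $f(x)\equiv_T c$ for almost every $x$.*
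2. *There is $w\in[0,1]^\omega$ with $f(x)\equiv_T J_w(x)$ for almost every $x$.*

*Every $w$ occurs. Moreover, $J_v(x)\le_T J_w(x)$ almost everywhere if and only if $v\le w$ in the continuous degrees.*

Thus the nonconstant measurable functions on the Turing degrees, modulo null sets, form a partial order isomorphic to the continuous degrees. There is no uniformity, monotonicity or countable-to-one hypothesis.

A countable Borel equivalence relation $F$ is *measure universal* if every countable Borel equivalence relation on a standard probability space Borel reduces to $F$ on a conull set. Marks [Ma] proved that $\equiv_1$ is measure universal.

**Theorem B.** *There is an essentially free, probability-measure-preserving action of a finitely generated free group whose orbit relation does not Borel reduce to $\equiv_T$ on any set of positive measure. Hence $\equiv_T$ is not measure universal, and the universal treeable relation $E_{\infty T}$ does not Borel reduce to it.*

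The next two theorems are proved in ZF + DC, assuming that either $f$ is Borel or AD holds.

**Theorem C.** *Let $f$ be Turing invariant. Then exactly one of the following holds for all $x$ in a cone.*

- (I) *$f(x)\ge_T x$, and $f(x\oplus r)\equiv_T f(x)\oplus r$ for almost every $r$.*
- (II) *$f(x\oplus r)\equiv_T f(x)$ for almost every $r$.*

*If $f$ is countable-to-one, then* (I) *holds. If the induced map on degrees is injective, or just finite-to-one, then $f(x)\equiv_T x$ both on a cone and almost everywhere.*

The last sentence gives both parts of Martin's conjecture for finite-to-one maps of degrees.

**Theorem D.** *If $x\le_T y\iff f(x)\le_T f(y)$ for all $x,y$, then $f(x)\equiv_T x$ for every $x$.*

Every automorphism of the Turing degrees has a Borel representative [SW], so Theorem D extends the rigidity theorem of [OAI]. It needs neither surjectivity nor preservation of joins.

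We do not prove Martin's conjecture itself. Theorem C reduces part 1 to showing that functions of type (II) are constant in degree on a cone. That problem remains open, as does part 2 in general.

### Method

We use an idea from [Ste]: approximate the nonuniform Turing reductions by finitely many programs, and correct their errors by recursive voting along an expanding family of transformations. Error correction by voting goes back to von Neumann. We add three ingredients.

- A Reed–Solomon code built into the transformations lets $f(x)$ recover the random point $x$ itself.
- The value $f(x)$ computes a coarse description of the whole function $f$, and such descriptions can be improved uniformly. A contraction then yields a canonical description, which is the point $w$.
- Property (T) removes the countable-to-one hypothesis. This step is in the spirit of rigidity arguments for profinite actions [Io].

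## 2. Conventions and continuous degrees

Every measurable function agrees almost everywhere with a Borel function, so we work with Borel functions and Borel sets.

Let $G$ be the countable group of computable, $\lambda$-preserving homeomorphisms of $2^\omega$. Its elements preserve Turing degrees. For $H\le G$, call $f$ *$H$-invariant* if for each $h\in H$ we have $f(hx)\equiv_T f(x)$ almost everywhere. We prove Theorem A for all $G$-invariant functions.

A *name* of $w\in[0,1]^\omega$ is an array of rationals $q_{n,k}$ with $|q_{n,k}-w_n|\le2^{-k}$. A real *computes $w$* if it computes a name of $w$. Write $v\le w$ if every real that computes $w$ computes $v$. The resulting degrees are the *continuous degrees*. They contain the Turing degrees, since $2^\omega\subseteq[0,1]^\omega$, and the containment is proper [Mi].

Let $0.x$ be the number with binary expansion $x$. Define $J_w(x)$ to be the join of $x$ with the lexicographically least binary expansions of the numbers
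$$(w_n+0.x)/2,\qquad n\in\omega .$$
Then $J_w$ is Borel, and $J_w(x)$ computes $x$ and $w$. For all but countably many $x$, none of these numbers is dyadic. For such $x$, every real that computes $x$ and $w$ computes $J_w(x)$. This is the familiar "almost totality" of the continuous degrees; see [AIMS]. Redefining $J_w$ to be constant on the countably many exceptional degrees makes it Turing invariant everywhere.

The next lemma is the majority-vote argument of de Leeuw–Moore–Shannon–Shapiro and Sacks [Sa].

**Lemma 2.1.** *If $p\oplus r$ computes $w\in[0,1]^\omega$ for a set of $r$ of positive measure, then $p$ computes $w$.*

*Proof.* By countable additivity and Lebesgue density, some single functional computes a name of $w$ from $p\oplus r$ with probability greater than $3/4$. To approximate $w_n$ within $2^{-k}$, enumerate computations until outputs have appeared on a clopen set of measure at least $3/4$. The inaccurate outputs have total measure less than $1/4$, so a weighted median is accurate. ∎

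Write $\|\cdot\|$ for the supremum norm on sequences. An *$\varepsilon$-table* for $\xi\in[0,1]^\omega$ is a sequence $c$ of rationals in $[0,1]$ with $\|c-\xi\|\le\varepsilon$. The following lemma is the source of the continuous degree in Theorem A.

**Lemma 2.2.** *Let $1/\varepsilon$ be a positive integer. Suppose a Turing functional $\Lambda$ maps every $8\varepsilon$-table for $\xi$ to an $\varepsilon$-table for $\xi$. Then there is $w\in[0,1]^\omega$ with $\|w-\xi\|\le\varepsilon$ that is computed by every $\varepsilon$-table for $\xi$.*

*Proof.* Call a sequence a *grid sequence* if its values lie in $\{0,\varepsilon,2\varepsilon,\dots,1\}$. Let $\mathcal R$ be the set of grid sequences that are $8\varepsilon$-tables. Let $\mathcal B=\{v\in[0,1]^\omega:\|v-\xi\|\le\varepsilon\}$, a complete metric space. Following McShane's formula for Lipschitz extensions, define for $v\in\mathcal B$
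$$\Phi(v)_n=\sup_{c\in\mathcal R}\Big[\Lambda(c)_n-\tfrac12\big(\|c-v\|-\varepsilon\big)^+\Big].$$
Call the subtracted term the *penalty*. Clearly $\|\Phi(v)-\Phi(v')\|\le\frac12\|v-v'\|$.

From a name of $v$ we can compute a grid sequence $c^0$ with $\|c^0-v\|\le\varepsilon$. It lies in $\mathcal R$ and has penalty zero. Hence
$$\Lambda(c^0)_n\le\Phi(v)_n\le\sup_{c\in\mathcal R}\Lambda(c)_n ,$$
so $\Phi(v)\in\mathcal B$. Let $w\in\mathcal B$ be the unique fixed point of $\Phi$.

We claim that a name of $v\in\mathcal B$ uniformly computes a name of $\Phi(v)$. If $c\in\mathcal R$ and $\|c-c^0\|>6\varepsilon$, then the penalty of $c$ exceeds $2\varepsilon$, while $\Lambda(c)_n\le\Lambda(c^0)_n+2\varepsilon$. So $c$ does not affect the supremum. Conversely, every grid sequence within $6\varepsilon$ of $c^0$ lies in $\mathcal R$. The supremum may therefore be taken over
$$\mathcal R_0=\{c\text{ a grid sequence}:\|c-c^0\|\le6\varepsilon\}.$$

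This set is a product of finite sets, computable from $c^0$. By compactness we can find $\ell$ such that $\Lambda(\sigma)_n$ converges for every length-$\ell$ initial segment $\sigma$ of a member of $\mathcal R_0$. Among the extensions of $\sigma$, continuing with $c^0$ gives the least penalty. Thus
$$\Phi(v)_n=\max_\sigma\Big[\Lambda(\sigma)_n-\tfrac12\big(\max_{i<\ell}|\sigma_i-v_i|-\varepsilon\big)^+\Big],$$
a finite maximum. This proves the claim.

Any $\varepsilon$-table $c$ lies in $\mathcal B$, and $\|\Phi^k(c)-w\|\le2^{-k}$. So $c$ computes $w$. ∎

## 3. Expanders and cores

For a finite list $S$ of elements of $G$, put
$$P_Sh=\frac1{|S|}\sum_{s\in S}h\circ s .$$
Call $S$ an *expander* if $P_S$ has norm at most $1/32$ on the mean-zero functions in $L^2(\lambda)$. The group generated by an expander is ergodic.

Fix an expander $S$. The *neighbours* of $x$ are the points $sx$ for $s\in S$, counted with multiplicity. Let $N(A)$ be the set of points with at least $1/8$ of their neighbours in $A$. Write $N^k$ for the $k$th iterate of $N$.

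**Lemma 3.1.**

1. *If $\lambda(W)\le1/16$, then $\lambda(N^k(W))\le4^{-k}\lambda(W)$.*
2. *If $\lambda(B)\le1/32$, there is a set $K$ disjoint from $B$, with $\lambda(K)\ge1-2\lambda(B)$, such that for every $W$ and $k$:*

$$\text{each point of }K\setminus N^{k+1}(W)\text{ has more than }3/4\text{ of its neighbours in }K\setminus N^k(W).\tag{$*$}$$

We call $K$ a *core avoiding $B$*.

*Proof.* (1) On $N(W)$ we have $P_S1_W-\lambda(W)\ge1/16$. Chebyshev's inequality gives
$$\lambda(N(W))\le16^2\cdot32^{-2}\,\lambda(W)=\lambda(W)/4 .$$
Now iterate.

(2) Put $B_0=B$ and $B_{n+1}=B\cup N(B_n)$. These sets increase, and $\lambda(B_n)\le2\lambda(B)$ by induction and (1). Let $K$ be the complement of their union. A point with at least $1/8$ of its neighbours outside $K$ lies in some $N(B_n)$, and so is itself outside $K$.

Therefore a point of $K\setminus N^{k+1}(W)$ has fewer than $1/8$ of its neighbours outside $K$. It also has fewer than $1/8$ of them in $N^k(W)$. This gives $(*)$. ∎

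The core does not depend on $W$. This lets us run infinitely many error-correcting computations correctly on one set of positive measure.

The next lemma is essentially [Ste, Lemmas 1.1 and 3.3].

**Lemma 3.2.** *Let $f$ be injective on a conull set, and let $\varepsilon>0$.*

1. *For each Borel $e:2^\omega\to\omega$ there is a continuous, hence computable, map $\pi:2^\omega\to\omega$ with $\pi(f(x))=e(x)$ outside a set of measure less than $\varepsilon$.*
2. *If $g$ is Borel and $g(x)\le_T f(x)$ almost everywhere, there is a Turing functional $\Psi$ with $\Psi(f(x))=g(x)$ outside a set of measure less than $\varepsilon$.*

*Proof.* By the Lusin–Souslin theorem, $e=\tilde e\circ f$ almost everywhere for some Borel $\tilde e$. Approximate $\tilde e$, in the measure $f_*\lambda$, by a function of finitely many bits. This gives (1). For (2), apply (1) to the least index of a reduction of $g(x)$ to $f(x)$. ∎

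## 4. A free action containing a code

Let $\mathbb F$ be the field with $q=2^{12}$ elements, and let $m=2^{14}$. Let $\Gamma$ be the free group on the generators $\gamma_*$ and $\gamma_{t,i}$, for $t\in\mathbb F$ and $i<m$. Using a computable bijection between $\omega$ and $\Gamma$, let $\Gamma$ act on $\Omega=\mathbb F^\omega$ by the Bernoulli shift.

For $a\in\Omega$, let $a^0$ and $a^1$ be its even and odd subsequences, so that $a=a^0\oplus a^1$. On $X=\Omega^3$ define
$$
\begin{aligned}
s_{t,i}(a,y,z)&=\big(a^0+ta^1,\ \gamma_{t,i}(a^1\oplus y),\ \gamma_{t,i}z\big),\\
s_*(a,y,z)&=\big(a+(y\oplus z),\ y,\ \gamma_*z\big).
\end{aligned}
$$
These are computable automorphisms of the compact group $X$, so they preserve Haar measure. Writing field elements as blocks of bits, we identify $X$ with $(2^\omega,\lambda)$.

Sending $\gamma_{t,i}$ to $s_{t,i}$ and $\gamma_*$ to $s_*$ defines an action of $\Gamma$ on $X$. On the last coordinate this is the Bernoulli shift. Hence the action is essentially free, and we may regard $\Gamma$ as a subgroup of $G$. From now on, $S$ is the list of the maps $s_{t,i}$.

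**Lemma 4.1.** *$S$ is an expander.*

*Proof.* Let $h$ have mean zero. Write $h=h_0+h_1$, where $h_0=\mathbb E[h\mid a]$.

For $t\ne t'$, the sequences $a^0+ta^1$ and $a^0+t'a^1$ are independent. So the $q$ functions $h_0(a^0+ta^1)$ are orthogonal, and $\|P_Sh_0\|_2=q^{-1/2}\|h_0\|_2$.

For $h_1$, factor $s_{t,i}=\hat\gamma_{t,i}\circ\theta_t$, where
$$\theta_t(a,y,z)=(a^0+ta^1,\ a^1\oplus y,\ z),\qquad \hat\gamma(a,y,z)=(a,\gamma y,\gamma z).$$
The function $h_1$ lies in the closed span of the characters of $X$ that are nontrivial on $(y,z)$. The maps $\hat\gamma$ permute these characters freely, because no nontrivial element of $\Gamma$ preserves a nonempty finite subset of $\Gamma$. So this span is a sum of copies of the regular representation.

We recall the standard estimate there. Let $L_i$, for $i<m$, be the translations of $\ell^2(\Gamma)$ by distinct free generators $\gamma_i$. Let $p_i$ project onto the reduced words that begin with $\gamma_i^{-1}$. The vectors $p_iv$ are orthogonal. So are the vectors $L_i(1-p_i)v$, since they are supported on words that begin with $\gamma_i$. Hence
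$$\Big\|\sum_iL_iv\Big\|_2\le\sum_i\|p_iv\|_2+\Big\|\sum_iL_i(1-p_i)v\Big\|_2\le2\sqrt m\,\|v\|_2 .$$

Apply this for each $t$, and use that $\theta_t$ preserves measure. We get $\|P_Sh_1\|_2\le2m^{-1/2}\|h_1\|_2$. Finally, $q^{-1/2}+2m^{-1/2}=1/32$. ∎

## 5. The main technical theorem

**Theorem 5.1.** *Let $f:X\to2^\omega$ be Borel, $\Gamma$-invariant, and injective on a set of positive measure. Then there is $w\in[0,1]^\omega$ with $f(x)\equiv_T J_w(x)$ almost everywhere.*

We may assume that $f$ is injective on a conull set. Indeed, let $f$ be injective on $A$, where $\lambda(A)>0$, and enumerate $\Gamma$ as $(g_n)$. By ergodicity, for almost every $x$ there is a least $n$ with $g_nx\in A$. Replace $f(x)$ by $0^n1f(g_nx)$. This preserves its degree almost everywhere.

By Lemma 3.2, choose functionals $\Psi_s$ such that $\Psi_s(f(x))=f(sx)$ for all $s\in S$ and all $x$ outside a set of measure at most $1/32$. Let $K$ be a core avoiding that set. Then $\lambda(K)\ge15/16$.

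When an algorithm uses $\Psi_s(p)$ as an oracle, it answers each query by running $\Psi_s$, and it diverges if that computation diverges. Computations for different $s$ are run in parallel.

### Step 1. The value computes the argument

**Lemma 5.2.** *$x\le_T f(x)$ almost everywhere.*

*Proof.* Write $x=(a,y,z)$. We define algorithms $D_k$, uniformly in $k$. By Lemma 3.2, choose $D_0$ with $D_0(f(x))=a(0)$ outside a set $W$ of measure at most $1/16$.

On oracle $p$, the algorithm $D_{k+1}$ searches for a word $u\in\mathbb F^{2^{k+1}}$ such that
$$D_k(\Psi_{s_{t,i}}(p))=u^0+tu^1$$
for more than $3/4$ of the pairs $(t,i)$, and outputs it. At most one word qualifies. Indeed, two qualifying words $u,v$ satisfy $u^0+tu^1=v^0+tv^1$ for more than half of the pairs. So they satisfy it for two values of $t$, which forces $u=v$.

We claim that
$$D_k(f(x))=a{\restriction}2^k\qquad\text{for all }x\in K\setminus N^k(W).$$
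This holds for $k=0$. Let $x\in K\setminus N^{k+1}(W)$. Then $\Psi_s(f(x))=f(sx)$ for all $s\in S$. By $(*)$ and induction, more than $3/4$ of the pairs $(t,i)$ return $(a^0+ta^1){\restriction}2^k$. So $u=a{\restriction}2^{k+1}$ qualifies, which proves the claim.

The union of the sets $N^k(W)$ has measure at most $1/12$. Hence $a\le_T f(x)$ on a set of measure greater than $1/2$. With positive probability, both $x$ and $s_*x$ lie in this set and $f(s_*x)\equiv_T f(x)$. Then $f(x)$ computes both $a$ and $a+(y\oplus z)$, so it computes $x$.

The set $\{x:x\le_T f(x)\}$ is $\Gamma$-invariant modulo null sets. By ergodicity it is conull. ∎

### Step 2. The value computes a coarse description of $f$

Let $(C_n)$ be an effective enumeration, without repetition, of the clopen subsets of $X\times2^\omega$. Put
$$A_n=\{x:(x,f(x))\in C_n\},\qquad \xi_n=\lambda(A_n).$$
For the rest of this section, "table" means a table for this $\xi$.

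**Lemma 5.3.** *For each $\varepsilon>0$ and almost every $x$, the real $f(x)$ computes an $\varepsilon$-table.*

*Proof.* By Lemma 5.2 we may use the oracle $(x,f(x))$. Choose $\ell$ with $32^{-2\ell}\le\varepsilon^2/32$. Let $S^\ell$ list all products of $\ell$ members of $S$, so that $P_{S^\ell}=P_S^\ell$. By Chebyshev's inequality, for every $n$,
$$\lambda\{x:|P_S^\ell1_{A_n}(x)-\xi_n|>\varepsilon\}\le1/32 .$$
Choose functionals $\Psi'_g$, for $g\in S^\ell$, such that all the equations $\Psi'_g(f(x))=f(gx)$ hold outside one set of measure at most $1/32$.

Let $M_{n,0}(x,p)$ compute the fraction of $g\in S^\ell$ with $(gx,\Psi'_g(p))\in C_n$. Call an output *accurate* if it is within $\varepsilon$ of $\xi_n$. Then $M_{n,0}(x,f(x))$ halts and is accurate outside a set $W_n$ of measure at most $1/16$.

The algorithm $M_{n,k+1}(x,p)$ runs the computations $M_{n,k}(sx,\Psi_s(p))$, for $s\in S$, until $3/4$ of them have halted. It returns a median of their outputs.

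By induction on $k$, the computation $M_{n,k}(x,f(x))$ halts and is accurate for all $x\in K\setminus N^k(W_n)$. For the inductive step, $(*)$ shows that more than $3/4$ of the subcomputations halt and are accurate. So fewer than a third of the collected outputs are inaccurate, and the median is accurate.

Thus $(M_{n,n}(x,f(x)))_{n\in\omega}$ is an $\varepsilon$-table whenever $x\in K\setminus\bigcup_nN^n(W_n)$. This set has measure at least $15/16-1/12>0$. Ergodicity completes the proof. ∎

### Step 3. A coarse description recovers $f$

Put $\delta=1/48$.

**Lemma 5.4.**

1. *For every $\varepsilon>0$ there is a Turing functional that maps every $\delta$-table to an $\varepsilon$-table.*
2. *For every $\delta$-table $c$, we have $f(x)\le_T c\oplus x$ almost everywhere.*

*Proof.* Fix a rational $\eta$ with $0<\eta\le1/16$. Apply Lemma 3.2 to the functions $f\circ s$. We get functionals $\Theta_s$ with
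$$\Theta_s(f(sx))=f(x)\qquad(s\in S)$$
outside a set of measure at most $\eta/2$. Let $K'$ be a core avoiding that set, so $\lambda(K')\ge1-\eta$. These choices do not depend on any table.

Now let $c$ be a $\delta$-table. For each $n$, search for a continuous map $F_n:X\to2^n$ such that $c$ assigns a value at least $1-2\delta$ to the clopen set $\{(x,p):p{\restriction}n=F_n(x)\}$. The search halts, because $f(x){\restriction}n$ agrees with some continuous map outside a set of measure at most $\delta$. For the map we find, the set
$$V_n=\{x:F_n(x)\ne f(x){\restriction}n\}$$
has measure at most $3\delta=1/16$.

We define partial functions $H_{n,k}(x)$ from $\{0,\dots,n-1\}$ to $\{0,1\}$. Put $H_{n,0}=F_n$. For $j<n$, put $H_{n,k+1}(x)(j)=b$ if the following holds for more than half of the $s\in S$: the functional $\Theta_s$, with oracle $H_{n,k}(sx)$ and input $j$, outputs $b$ within $n$ steps and makes no query outside the domain of that oracle.

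Each $H_{n,k}$ is a continuous map from $X$ to a finite set. A finite description of it can be computed uniformly from $c,n,k$. We prove two claims by induction on $k$.

*Soundness: if $x\in K'\setminus N^k(V_n)$, then $H_{n,k}(x)\subseteq f(x)$.*

This is clear for $k=0$. In the inductive step, $(*)$ gives $H_{n,k}(sx)\subseteq f(sx)$ for more than $3/4$ of the $s$. None of these can vote for a wrong bit.

*Completeness: fix $x\in K'$ and $j,k$. For all sufficiently large $n$, if $x\notin N^k(V_n)$, then $H_{n,k}(x)(j)$ is defined.*

This is also clear for $k=0$. For the inductive step, let $u$ bound the uses and running times of the computations $\Theta_s(f(sx))(j)$. They all halt because $x\in K'$. Apply the inductive hypothesis to the finitely many neighbours of $x$ in $K'$ and to all positions below $u$. By soundness, for large $n$ every neighbour $sx\in K'\setminus N^k(V_n)$ satisfies $H_{n,k}(sx)\supseteq f(sx){\restriction}u$. Each such neighbour votes for $f(x)(j)$. If $x\notin N^{k+1}(V_n)$, they form a majority by $(*)$.

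Let $Z_{n,k}$ be the clopen set of $x$ for which $H_{n,k}(x)$ is defined on $\{0,\dots,k-1\}$. Completeness and Lemma 3.1 give
$$\liminf_n\lambda(Z_{n,k})\ge1-\eta-4^{-k}/16 .$$
So from $c$ we can find, by search, a number $n(k)$ with $\lambda(Z_{n(k),k})\ge1-\eta-4^{-k}$. Write
$$H_k=H_{n(k),k},\qquad Z_k=Z_{n(k),k},\qquad Y_k=N^k(V_{n(k)}).$$
Then $\lambda(Y_k)\le4^{-k}$, and soundness gives
$$H_k(x){\restriction}k=f(x){\restriction}k\qquad\text{for }x\in(K'\cap Z_k)\setminus Y_k.\tag{$**$}$$
The complement of this set has measure at most $2\eta+2\cdot4^{-k}$.

For (1), take $\eta\le\varepsilon/4$. Given a clopen set $C$, choose $k$ so that $4^{-k}\le\eta$ and membership of $(x,p)$ in $C$ depends only on $x$ and $p{\restriction}k$. Output the rational number
$$\lambda\{x\in Z_k:(x,H_k(x){\restriction}k)\in C\}.$$
By $(**)$, its error is at most $4\eta\le\varepsilon$.

For (2), take $\eta=1/16$. By the Borel–Cantelli lemma, almost every $x$ lies in only finitely many $Y_k$. By Fatou's lemma, $\lambda(\limsup_kZ_k)\ge1-\eta$. So with positive probability, $x$ lies in $K'$, in infinitely many $Z_k$, and in only finitely many $Y_k$.

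For such $x$, the real $f(x)$ is the union of the strings $H_k(x){\restriction}k$ over all sufficiently large $k$ with $x\in Z_k$. Hence $f(x)\le_T c\oplus x$. By ergodicity this holds almost everywhere. ∎

### Step 4. Proof of Theorem 5.1

Let $\varepsilon=\delta/8=1/384$. By Lemmas 5.4(1) and 2.2, there is $w$ with $\|w-\xi\|\le\varepsilon$ that is computed by every $\varepsilon$-table. By Lemmas 5.2 and 5.3, for almost every $x$ the real $f(x)$ computes both $x$ and $w$. So $J_w(x)\le_T f(x)$ almost everywhere.

Conversely, every name of $w$ computes a $\delta$-table. So for each $r$, Lemma 5.4(2) gives $f(x)\le_T J_w(r)\oplus x$ for almost every $x$. By Fubini's theorem, almost every $x$ satisfies
$$f(x)\le_T J_w(r)\oplus x\le_T J_w(x)\oplus r$$
for almost every $r$. Lemma 2.1 now gives $f(x)\le_T J_w(x)$. ∎

## 6. Removing injectivity

**Proposition 6.1.** *Let $f$ be Borel and $G$-invariant. Then either $f$ has constant degree almost everywhere, or $f$ is injective on a set of positive measure.*

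*Proof.* If some fibre of $f$ has positive measure, ergodicity gives the first alternative. So assume that every fibre is null. Then
$$R=\{(x,x'):f(x)=f(x')\}$$
is $\lambda\times\lambda$-null.

By interleaving digits, identify $2^\omega$ with $Y=\mathbb Z_2^3$, where $\mathbb Z_2$ is the ring of $2$-adic integers. The affine action of $\Sigma=\mathbb Z^3\rtimes\mathrm{SL}_3(\mathbb Z)$ on $Y$ is by elements of $G$. Let $\Sigma$ act diagonally on $Y^2$, and let $\Delta$ be the diagonal.

*Invariant measures.* We claim that every finite $\Sigma$-invariant Borel measure on $Y^2$ vanishes on $R\setminus\Delta$. Such a measure is invariant under the compact group $\mathbb Z_2^3\rtimes\mathrm{SL}_3(\mathbb Z_2)$, in which $\Sigma$ is dense. Since $\mathrm{SL}_3(\mathbb Z_2)$ is transitive on $Y\setminus2Y$, the orbits of this compact group off $\Delta$ are the clopen sets
$$\{(x,x'):x-x'\in2^kY\setminus2^{k+1}Y\},\qquad k\in\omega.$$
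On each orbit an invariant measure is unique up to a scalar, so it is a multiple of $\lambda\times\lambda$. The claim follows.

*An almost invariant measure.* The group $\Sigma$ has property (T) [BHV, Chapter 1]. So there are a finite set $Q\subseteq\Sigma$ and $\beta>0$ with the following property. In any unitary representation of $\Sigma$, a unit vector that each element of $Q$ moves by less than $\beta$ is within $1/2$ of an invariant vector. Fix $0<\varepsilon<\beta^2/6$.

For $s\in Q$, consider the least pair of indices witnessing $f(x)\equiv_T f(sx)$. For large enough $n$, all these pairs are functions of
$$\alpha(x)=x\bmod2^n$$
on a set $A$ with $\lambda(A)\ge1-\varepsilon$. Put $u(x)=(\alpha(x),f(x))$. The residues $\alpha(x)$ and $\alpha(sx)$ determine each other, and on $A$ they determine the indices. Hence, for each $s\in Q$, the maps $u$ and $u\circ s$ have the same fibres on $A$.

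For a finite measure $\nu$ with disintegration $(\nu_y)$ over $u$, write
$$\nu\otimes_u\nu=\int\nu_y\times\nu_y\,d(u_*\nu)(y).$$
Put $\mu=\lambda\otimes_u\lambda$. This is a probability measure on $R$.

Let $\nu=\lambda|_A$ and $\theta(y)=\lambda_y(A)$. Then
$$\nu\otimes_u\nu=\int\frac{\lambda_y|_A\times\lambda_y|_A}{\theta(y)}\,d(u_*\lambda)(y),$$
where the integrand is zero if $\theta(y)=0$. In total variation norm,
$$\|\mu-\nu\otimes_u\nu\|\le\int\big[(1-\theta^2)+(\theta-\theta^2)\big]\,d(u_*\lambda)\le3\varepsilon .$$
The same estimate holds with $u\circ s$ in place of $u$. Also $\nu\otimes_u\nu=\nu\otimes_{u\circ s}\nu$, since the fibres agree on $A$. Finally, $s_*(\lambda\otimes_{u\circ s}\lambda)=\mu$. Therefore
$$\|s_*\mu-\mu\|\le6\varepsilon\qquad(s\in Q).$$

*Applying property (T).* Let $\sigma$ be a convex combination of all the $\Sigma$-translates of $\mu$, with positive weights. It is quasi-invariant. Let $\pi$ be the Koopman representation on $L^2(\sigma)$, and put $\zeta=\sqrt{d\mu/d\sigma}$. Since $(\sqrt a-\sqrt b)^2\le|a-b|$, for $s\in Q$ we have
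$$\|\pi(s)\zeta-\zeta\|_2^2\le\|s_*\mu-\mu\|<\beta^2 .$$
So there is an invariant vector $\zeta'$ with $\|\zeta-\zeta'\|_2\le1/2$. The measure $|\zeta'|^2\sigma$ is invariant, so by the claim $\zeta'$ vanishes $\sigma$-almost everywhere on $R\setminus\Delta$. Hence $\mu(R\setminus\Delta)\le1/4$, and
$$\int\lambda_{u(x)}(\{x\})\,d\lambda(x)=\mu(\Delta)>0 .$$

For some $k$, then, the set $\{x:\lambda_{u(x)}(\{x\})\ge1/k\}$ has positive measure. On this set $u$ is at most $k$-to-one. Since $\alpha$ has finite range, $f$ is finite-to-one there. By the Lusin–Novikov theorem, $f$ is injective on a subset of positive measure. ∎

## 7. Proofs of the main theorems

### Theorem A

Proposition 6.1 and Theorem 5.1 give the two alternatives. They are exclusive, because $J_w(x)\ge_T x$ and a fixed real computes only countably many reals. Section 2 shows that every $w$ occurs.

If $v\le w$, then $J_w(x)$ computes $x$ and $v$, so $J_v(x)\le_T J_w(x)$ almost everywhere. Conversely, suppose this inequality holds almost everywhere, and let $p$ compute $w$. For almost every $x$, the real $p\oplus x$ computes $J_w(x)$, and hence computes $v$. By Lemma 2.1, $p$ computes $v$. ∎

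### Theorem B

Take the action of Section 4. Suppose its orbit relation has a Borel reduction $f$ to $\equiv_T$ on a set of positive measure. Extend $f$ to a Borel reduction on the saturation of that set, which is conull.

This reduction is $\Gamma$-invariant and countable-to-one. By Lusin–Novikov it is injective on a set of positive measure. So Theorem 5.1 gives $w$ with $f(x)\equiv_T J_w(x)$ almost everywhere.

Let $\tau$ add $1$ to the coordinate $a(0)$ of $(a,y,z)$ and fix all other coordinates. Then $\tau$ preserves measure and Turing degree, so $f(\tau x)\equiv_T f(x)$ almost everywhere.

However, $\tau x\ne x$, and these two points have the same coordinate $z$. Almost every $z$ has trivial stabilizer. So $\tau x\notin\Gamma x$ almost everywhere, a contradiction.

The orbit relation is treeable on the free part of the action. This gives the assertion about $E_{\infty T}$. ∎

### Theorems C and D

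Under AD, every set of reals is measurable, and every Turing-invariant set contains or omits a cone. For Borel sets both facts hold without AD. The statements about cones are Martin's theorem [Mar]. Below, $+$ is bitwise addition modulo $2$.

**Lemma 7.1.** *Let $f$ be Turing invariant, and let $b\in2^\omega$.*

1. *For almost every $r$, the real $x=b\oplus r$ satisfies* (I) *or* (II). *It satisfies* (I) *if $f$ is countable-to-one.*
2. *If $f$ is finite-to-one on degrees, then $f(b\oplus r)\equiv_T b\oplus r$ for almost every $r$.*

*Proof.* (1) Apply Theorem A to $f_b(r)=f(b\oplus r)$.

Suppose first that $f_b$ has constant degree almost everywhere. Then $f_b(r\oplus r')\equiv_T f_b(r)$ for almost every pair $(r,r')$, and Fubini's theorem gives (II). This case cannot occur if $f$ is countable-to-one.

Otherwise, $f_b(r)\equiv_T J_w(r)$ almost everywhere for some $w$. The map $r\mapsto r+b$ preserves measure, and $f_b(r+b)\equiv_T f_b(r)$. So for almost every $r$, the real $f_b(r)$ computes both $r$ and $r+b$. Hence it computes $b\oplus r$. Also, for almost every pair $(r,r')$,
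$$f_b(r\oplus r')\equiv_T J_w(r\oplus r')\equiv_T J_w(r)\oplus r'\equiv_T f_b(r)\oplus r'.$$
This gives (I).

(2) We are in the second case, and it remains to show that $b$ computes $w$. For $k\in\omega$ define
$$\tau_k(r_0\oplus r_1)=r_0\oplus\big(r_1+0^kJ_w(r_0)\big).$$
Each $\tau_k$ is a measure-preserving involution, and $J_w(\tau_kr)\equiv_T J_w(r)$ almost everywhere. So for almost every $r$, the reals $b\oplus\tau_kr$ all have images of the same degree. Two of them, with indices $k<l$, must be Turing equivalent.

Then $b\oplus\tau_kr$ computes $0^kJ_w(r_0)+0^lJ_w(r_0)$. From this sum it recovers $J_w(r_0)$ bit by bit, so it computes $w$.

For some fixed $k$ this happens with positive probability. Since $\tau_k$ preserves measure, Lemma 2.1 shows that $b$ computes $w$. Thus $f_b(r)\le_T b\oplus r$ almost everywhere. The reverse inequality was proved in (1). ∎

*Proof of Theorem C.* The sets of $x$ satisfying (I) and (II) are Turing invariant, and they are Borel if $f$ is. They are disjoint, because $f(x)$ cannot compute almost every real. By Lemma 7.1(1), their union meets every cone. So one of them contains a cone, and this is the first set if $f$ is countable-to-one.

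If $f$ is finite-to-one on degrees, Lemma 7.1(2) shows that $\{x:f(x)\equiv_T x\}$ meets every cone, and so contains one. Taking $b$ computable shows that this set is conull. ∎

*Proof of Theorem D.* The function $f$ is Turing invariant and injective on degrees. Fix $x$. By Lemma 7.1(2), for almost every $r$,
$$f(x)\le_T f(x\oplus r)\equiv_T x\oplus r .$$
So $f(x)\le_T x$ by Lemma 2.1.

Now put $b=f(x)$. For almost every $r$,
$$f(x)\le_T b\oplus r\equiv_T f(b\oplus r).$$
Since $f$ reflects the order, $x\le_T b\oplus r$ for almost every $r$. Lemma 2.1 gives $x\le_T b=f(x)$. ∎

## References

- [AIMS] U. Andrews, G. Igusa, J. S. Miller, M. Soskova, *Characterizing the continuous degrees*, Israel J. Math. 234 (2019).
- [BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.
- [CHM] S. Coskey, J. D. Hamkins, R. Miller, *The hierarchy of equivalence relations on the natural numbers under computable reducibility*, Computability 1 (2012).
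- [FFN] E. Fokina, S.-D. Friedman, A. Nies, *Equivalence relations that are $\Sigma^0_3$ complete for computable reducibility*, WoLLIC 2012.
- [IMNN] E. Ianovski, R. Miller, K. M. Ng, A. Nies, *Complexity of equivalence relations and preorders from computability theory*, J. Symbolic Logic 79 (2014).
- [Io] A. Ioana, *Cocycle superrigidity for profinite actions of property (T) groups*, Duke Math. J. 157 (2011).
- [LS] P. Lutz, B. Siskind, *Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions*, arXiv:2305.19646.
- [Ma] A. Marks, *Uniformity, universality, and computability theory*, J. Math. Logic 17 (2017); arXiv:1606.01976.
- [Mar] D. A. Martin, *The axiom of determinateness and reduction principles in the analytical hierarchy*, Bull. Amer. Math. Soc. 74 (1968); *Borel determinacy*, Ann. of Math. 102 (1975).
- [Mi] J. S. Miller, *Degrees of unsolvability of continuous functions*, J. Symbolic Logic 69 (2004).
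- [MSS] A. Marks, T. Slaman, J. Steel, *Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations*, arXiv:1109.1875.
- [OAI] OpenAI, *Rigidity of the Turing degrees*, preprint, September 24, 2026.
- [Sa] G. Sacks, *Degrees of Unsolvability*, Princeton University Press, 1963.
- [SS] T. Slaman, J. Steel, *Definable functions on degrees*, Cabal Seminar 81–85, Springer, 1988.
- [St] J. Steel, *A classification of jump operators*, J. Symbolic Logic 47 (1982).
- [Ste] T. Steifer, *On the nonuniversality of Turing equivalence*, arXiv:2612.13960.
- [SW] T. Slaman, W. H. Woodin, *Definability in degree structures*, manuscript, 2005, Section 6.3.
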